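# Positive surface group representations dominate Fuchsian representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the translation length spectrum of every Θ-positive representation of a closed surface group dominates that of a principal Fuchsian representation. This includes all Hitchin and all maximal representations. Outside the Fuchsian locus, the domination holds with a uniform factor greater than 1. The proof rests on a sharp reverse Ptolemy inequality for positive quadruples of flags.

## 1. Introduction

Let $\Gamma$ be the fundamental group of a closed oriented surface of genus at least 2. For a point $j$ of Teichmüller space, let $\ell_j$ be its length function.

Let $\mathfrak g$ be a simple real Lie algebra with a Θ-positive structure. By [GW] there are four families:

1. split algebras, where the positive representations are the Hitchin representations [FG];
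2. Hermitian algebras of tube type, where they are the maximal representations [BIW];
3. $\mathfrak{so}(n+1,n')$ with $n\ge2$ and $n'\ge n+2$;
4. the real forms of $F_4,E_6,E_7,E_8$ with restricted root system $F_4$.

Let $G$ be the group of automorphisms of $\mathfrak g$ that act trivially on the restricted Dynkin diagram. Every connected group with Lie algebra $\mathfrak g$ maps to $G$. Let $\iota:\mathrm{PSL}_2(\mathbb R)\to G$ be the Θ-principal homomorphism, and define $h$ by $\iota(\mathrm{diag}(e^{t/2},e^{-t/2}))=\exp(th)$. Scale the Killing form so that $\langle h,h\rangle=1$. For $\rho:\Gamma\to G$, let $J_\rho(\gamma)$ be the Jordan projection of $\rho(\gamma)$, and put
$$L_\rho(\gamma)=\langle h,J_\rho(\gamma)\rangle,\qquad \ell_\rho(\gamma)=\|J_\rho(\gamma)\|.$$
Thus $\ell_\rho$ is the translation length on the Riemannian symmetric space, and $L_\rho\le\ell_\rho$. In terms of the eigenvalue moduli $\chi_1\ge\chi_2\ge\cdots$,
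$$L_\rho=\frac{6}{N(N^2-1)}\sum_{i=1}^N(N+1-2i)\log\chi_i\qquad\text{and}\qquad L_\rho=\frac2N\sum_{i=1}^N\log\chi_i$$
for Hitchin representations into $\mathrm{PSL}_N(\mathbb R)$ and maximal representations into $\mathrm{Sp}(2N,\mathbb R)$, respectively.

Call $\rho$ *Fuchsian* if it is conjugate to $(\iota\circ j)\cdot z$, where $z$ takes values in the compact centralizer of $\iota$. In that case $L_\rho=\ell_\rho=\ell_j$.

### The problem and previous results

Is the length spectrum of a Hitchin or maximal representation always at least that of a Fuchsian one? The question goes back to Lee and Zhang; see the introductions of [Th] and [CTT].

- Tholozan [Th] proved this for $\mathrm{PSL}_3(\mathbb R)$.
- Collier, Tholozan and Toulisse [CTT] proved it for maximal representations in rank two. Mazzoli and Viaggi [MV] gave a second proof.
- For the Hilbert length $\log(\chi_1/\chi_N)$ it is false when $N\ge4$, by an argument of Labourie [LZ].
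- Gupta [Gu] proved that a Hitchin representation into $\mathrm{PSL}_N(\mathbb R)$ dominates a symplectic or orthogonal Hitchin representation, for the Hilbert length and for the translation length. He left strict domination open.

Some consequences of domination are known more widely: non-sharp collar lemmas [LZ, BP, BGLPW], and entropy bounds and rigidity [PS, PSW, Y]. To my knowledge, Fuchsian domination was not known for the Hitchin or maximal representations of any simple group of real rank at least three. We prove it for the translation length in all four families.

**Theorem A.** *Let $\rho:\Gamma\to G$ be Θ-positive.*

1. *For every pants decomposition there is a hyperbolic structure $j$ such that $\ell_j\le L_\rho\le\ell_\rho$ on $\Gamma$, and $\ell_j=L_\rho$ on the pants curves.*
2. *If $\rho$ is not Fuchsian, there are a hyperbolic structure $j$ and a constant $C>1$ with $L_\rho\ge C\ell_j$.*

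A maximal representation into any simple Hermitian group preserves a tube type subdomain and acts maximally on it [BIW]. So the translation length statements hold for these groups as well.

**Corollary.** *Let $\rho$ be Θ-positive.*

1. *(Sharp collar lemma.) If the axes of $\gamma$ and $\eta$ cross, then $\sinh\frac{L_\rho(\gamma)}2\,\sinh\frac{L_\rho(\eta)}2>1$.*
2. *If $\rho$ is Hitchin in $\mathrm{PSL}_N(\mathbb R)$, there is $j$ with $\log(\chi_1/\chi_N)\ge\frac23(N-1)\ell_j$. Thus the original Hilbert length conjecture holds up to the factor $2/3$, for every $N$.*

*Proof.* The first inequality is classical, and sharp, for closed hyperbolic surfaces [Be, §11.6]. The second follows from $\sum(N+1-2i)\log\chi_i\le\frac{N^2}4\log(\chi_1/\chi_N)$. ∎

In §2 we attach to transverse flags $x,y$ a number $\lambda_{xy}>0$ that generalizes Penner's λ-length. Theorem A follows from a statement about four flags.

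**Theorem B (reverse Ptolemy inequality).** *Every positive quadruple $(a,b,c,d)$ satisfies*
$$\lambda_{ac}\lambda_{bd}\ \ge\ \lambda_{ab}\lambda_{cd}+\lambda_{ad}\lambda_{bc}.$$
*Equality holds exactly when the four flags lie on a principal circle.*

### Method

The starting point is the proof of the Collar Lemma by Burger and Pozzetti [BP]. They express the cyclic order of a framing as positivity of matrices, take determinants, and apply superadditivity of the geometric mean. We isolate this mechanism as Lemma 3. It gives Theorem B in the Hermitian case, and §§4–8 extend it to the other families. We then propagate the inequality across a lamination of the surface.

Building hyperbolic structures from a cross-ratio, and the Weil–Petersson midpoint argument, follow [MV]. Log-convexity of polynomials with positive coefficients, used in §6, is also the main tool of [Gu].

## 2. Positivity and λ-lengths

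Let $P=LU$ and $P^-=LU^-$ be the standard opposite parabolic subgroups of type $\Theta=\{\alpha_1,\dots,\alpha_n\}$. Let $\infty,0\in G/P$ be the flags they fix. Let $K$ be the standard maximal compact subgroup, $\theta$ the Cartan involution, and $\mathfrak b$ the split centre of $\mathfrak l=\mathrm{Lie}(L)$.

The $\mathfrak b$-weight space of $\alpha_i$ contains an open symmetric cone $c_i$ on which $L^\circ$ acts transitively. Put $c_i^-=-\theta c_i$. Write $x_i(t)=\exp t$ for $t\in c_i$, and $y_i(s)=\exp s$ for $s\in c_i^-$. We use the following facts from [GW]; (F2) is the spectral theorem for symmetric cones [FK].

**(F1)** There are $\mathfrak{sl}_2$-triples $(e_i,h_i,f_i)$, with $e_i\in c_i$ and $f_i=-\theta e_i$, that generate a split simple algebra $\mathfrak g_\Theta$ with Cartan subalgebra $\mathfrak b$. Its roots are the nonzero weights of $\mathfrak b$ in $\mathfrak g$. In particular $x_i$ commutes with $y_{i'}$ for $i\ne i'$. In families 2, 3, 4 the type of $\mathfrak g_\Theta$ is $A_1,B_n,G_2$. In the last two cases only the short simple root has a cone of dimension greater than 1.

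We have $\alpha_i(h)=1$. If $2h=\sum r_ih_i$, then $\iota$ is given by the triple $(\sum\sqrt{r_i}e_i,\,2h,\,\sum\sqrt{r_i}f_i)$.

**(F2)** Each $(e_i,h_i,f_i)$ is a sum of $m_i$ commuting triples $(e_{ik},h_{ik},f_{ik})$, where $h_{ik}\in\mathfrak l$ projects orthogonally to $h_i/m_i\in\mathfrak b$. Every pair in $c_i\times c_i^-$ is $L^\circ$-conjugate to a pair $(\sum_k\tau_ke_{ik},f_i)$ with all $\tau_k>0$.

**(F3)** Let $(i_1,\dots,i_m)$ be a reduced word for the longest Weyl element of $\mathfrak g_\Theta$. The map $(t_\mu)\mapsto\prod x_{i_\mu}(t_\mu)$ is a bijection from $\prod c_{i_\mu}$ onto a set $U_{>0}$ that does not depend on the word. This set is stable under left and right multiplication by the $x_i(t)$. Define $U^-_{>0}$ similarly. Then $U_{>0}\cdot0=U^-_{>0}\cdot\infty$ is a connected component of the set of flags transverse to $0$ and $\infty$, and so is $U_{>0}^{-1}\cdot0$.

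A quadruple is *positive* if it is a $G$-translate of
$$(\infty,\ v\cdot\infty,\ 0,\ u^{-1}\cdot0),\qquad u\in U_{>0},\quad v\in U^-_{>0}.\tag{1}$$
Positivity is invariant under dihedral permutations. A Θ-positive representation is Θ-Anosov, and its continuous limit map $\xi:\partial\Gamma\to G/P$ sends cyclically ordered quadruples to positive ones [GLW].

A *principal circle* is a $G$-translate of $\iota(\mathrm{PSL}_2(\mathbb R))\cdot\infty$. Its cyclically ordered quadruples are positive. A principal circle through $0$ and $\infty$ has the form $\{\infty\}\cup\exp(\mathbb RZ)\cdot0$ with $Z\in\mathrm{Lie}(U)$. Hence three distinct flags lie on at most one principal circle.

Let $A:L\to\mathfrak b$ be the homomorphism whose derivative is the orthogonal projection. Extend it to $U^-LU$ by $A(n^-ln)=A(l)$. Let $w=\iota\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so that $w^2=1$ and $wh=-h$. When $g_1\infty$ and $g_2\infty$ are transverse, define
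$$\Delta(g)=e^{\langle h,A(g)\rangle/2},\qquad\lambda(g_1U,g_2U)=\Delta(wg_1^{-1}g_2).$$
Since $\Delta(wl^{-1}w)=\Delta(l)$ for $l\in L$, the function $\lambda$ is symmetric, and replacing either $g_i$ by $g_il$ multiplies it by $\Delta(l)$. So the ratios
$$X_1=\frac{\lambda_{ab}\lambda_{cd}}{\lambda_{ac}\lambda_{bd}},\qquad X_2=\frac{\lambda_{ad}\lambda_{bc}}{\lambda_{ac}\lambda_{bd}},\qquad\Pi(a,b,c,d)=X_1+X_2$$
depend only on the flags and are $G$-invariant. On a principal circle, $\lambda$ is $|\det|$ on $\mathbb R^2$, so $\Pi=1$ for cyclically ordered points.

Choosing representatives $g_i\in K$ gives a continuous function $\lambda_{xy}$ on transverse pairs. It satisfies
$$\lambda_{gx,gy}=\omega(g,x)\,\omega(g,y)\,\lambda_{xy}\tag{2}$$
for a continuous positive cocycle $\omega$, and $\omega(l,0)=\Delta(l)$ for $l\in L$. Consequently, for positive $\rho$,
$$\omega(\rho(\gamma),\xi(\gamma^-))=e^{L_\rho(\gamma)/2}.\tag{3}$$
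For $(x,y)=g(\infty,0)$ put $H_{xy}=gh$. Directly from the definition, for lifts $\tilde x,\tilde y\in G/U$ and $Z\in\mathfrak g$,
$$\tfrac{d}{d\varepsilon}\big|_{0}\log\lambda(e^{\varepsilon Z}\tilde x,\tilde y)=\tfrac12\langle H_{xy},Z\rangle.\tag{4}$$

Finally, for $0<p<1$ and $q=1-p$, put
$$F_p=p\log(p/X_1)+q\log(q/X_2).$$
Then $\min_pF_p=-\log\Pi$. So Theorem B says that each $F_p$ is nonnegative on positive quadruples and can vanish only on principal circles.

## 3. Theorem B implies Theorem A

Pull back $\lambda$, $\omega$ and $\Pi$ to $\partial\Gamma$ by $\xi$. Complete the pants decomposition to a maximal geodesic lamination by adding three spiralling leaves in each pair of pants. Let $\Lambda$ be its lift to the universal cover, and let $V\subset\partial\Gamma$ be the dense set of endpoints of its leaves.

**Proposition 1.** *There is a hyperbolic structure $j$ with $\ell_j\le L_\rho$, and with equality on the pants curves. If the axis of $\gamma$ crosses a leaf $ab$ of $\Lambda$ and $\Pi(\gamma^-,a,\gamma^+,b)<1$, then $\ell_j(\gamma)<L_\rho(\gamma)$.*

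*Proof.* A *minorant* on $W\subset\partial\Gamma$ is a map $f:W\to(\mathbb R^2\setminus0)/\pm1$ such that:

- the induced map to $\mathbb{RP}^1$ is injective and preserves cyclic order;
- $|\det(fx,fy)|\le\lambda_{xy}$ for all $x\ne y$.

We say $f$ is *exact* on $xy$ if equality holds. A triple has a minorant that is exact on all three pairs, and it is unique up to $\mathrm{PSL}_2(\mathbb R)$.

*Gluing.* Let $W_1,W_2$ contain $a,b$ and lie in the two closed arcs bounded by $a,b$. Let $f_1,f_2$ be minorants on them, both exact on $ab$. After moving $f_2$ by a unique element of $\mathrm{PSL}_2(\mathbb R)$, they agree on $a$ and $b$. Their union $f$ is a minorant. Indeed, for $x,y$ on opposite sides of $ab$, Ptolemy's identity and Theorem B give
$$|\det(fx,fy)|\le\frac{\lambda_{xa}\lambda_{yb}+\lambda_{xb}\lambda_{ya}}{\lambda_{ab}}\le\lambda_{xy}.$$

*One pair of pants.* Let $\Omega$ be a component of the complement of the lifted pants curves. Its triangles form a tree under adjacency. Successive gluing gives a minorant $f$ on their vertices that is exact on their sides.

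Each boundary leaf $ab$ of $\Omega$ has exactly one endpoint, say $a$, among these vertices. There is a fan of leaves $ax_k$ with $x_k\to b$ monotonically. Normalize $f(a)=(1,0)$. Then $f(x_k)=\lambda_{ax_k}(t_k,1)$ with $t_k$ monotone, and
$$|t_k-t_0|\le\frac{\lambda_{x_0x_k}}{\lambda_{ax_0}\lambda_{ax_k}}.$$
The right side is bounded, so $f(x_k)$ converges. Define $f(b)$ to be the limit.

By continuity, the extension satisfies all the inequalities, is exact on $ab$, and weakly preserves cyclic order. It is also projectively injective. For the two ends of a boundary leaf this follows from exactness. Any other two points are separated on both sides by infinitely many triangle vertices.

*The whole surface.* Glue the regions $\Omega$ along their boundary leaves. This gives a minorant $f$ on $V$ that is exact on every leaf and continuous along every fan. By construction, these properties determine $f$ up to $\mathrm{PSL}_2(\mathbb R)$. By (2), the map $x\mapsto f(\gamma x)/\omega(\gamma,x)$ has the same properties. Hence
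$$f(\gamma x)=\omega(\gamma,x)\,j(\gamma)f(x)\tag{5}$$
for a homomorphism $j:\Gamma\to\mathrm{PSL}_2(\mathbb R)$.

Suppose $j(\gamma_k)\to1$ for distinct elements $\gamma_k$. Order preservation then gives $\gamma_kx\to x$ for all $x\in V$, contradicting properness of the action on triples. So $j$ is discrete and faithful.

*Lengths.* Put $R(x,y)=|\det(fx,fy)|/\lambda_{xy}\in(0,1]$. Let $x\in V$ not be fixed by $\gamma$. Applying (2) to the pair $(x,\gamma^-)$ and using (3) gives $\omega(\gamma^k,x)\asymp e^{-kL_\rho(\gamma)/2}$. The line $f(x)$ is not fixed by $j(\gamma)$, so (5) gives
$$R(x,\gamma^kx)\asymp e^{k(\ell_j(\gamma)-L_\rho(\gamma))/2}\qquad(k\to\infty).\tag{6}$$
Hence $\ell_j\le L_\rho$. If $\gamma$ is a pants curve, then $\gamma^-\in V$, and (3) and (5) show that $j(\gamma)$ has an eigenvalue of modulus $e^{-L_\rho(\gamma)/2}$. This gives equality.

For the last assertion, put $a_k=\gamma^ka$, $b_k=\gamma^kb$ and $M_k=\max(R(a,a_k),R(a,b_k))$. For $y\in\{a_{k+N},b_{k+N}\}$, Ptolemy's identity gives
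$$R(a,y)\le\Pi(a,a_k,y,b_k)\,M_k=\Pi(a_{-k},a,\gamma^{-k}y,b)\,M_k.$$
For $N$ large and all $k\ge N$, the factor $\Pi$ is close to $\Pi(\gamma^-,a,\gamma^+,b)<1$. So $M_k$ decays exponentially, and (6) gives $\ell_j(\gamma)<L_\rho(\gamma)$. ∎

This proves part 1 of Theorem A. For part 2 there are two cases.

**Two laminations give different structures $j_0,j_1$.** Join them by a Weil–Petersson geodesic $j_t$ [Wo]. By Wolf's formula [Wf], $\frac{d^2}{dt^2}\ell_{j_t}(\gamma)$ is at least the integral along $\gamma$ of a strictly positive function on the surface. This function is independent of $\gamma$ and continuous in $t$. So $\ell''\ge\varepsilon\ell$ along the segment, with $\varepsilon>0$ independent of $\gamma$. Therefore
$$L_\rho\ge\tfrac12(\ell_{j_0}+\ell_{j_1})\ge(1+\varepsilon/8)\,\ell_{j_{1/2}}.$$

**All laminations give the same $j$.** Then $\ell_j=L_\rho$ on all simple closed curves. Fix $\Lambda$. Whenever the axis of a simple $\gamma$ crosses a leaf $ab$, Proposition 1 and Theorem B put the images of $\gamma^-,a,\gamma^+,b$ on a principal circle.

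An axis that enters a triangle crosses two of its sides. Since three points determine a circle, the images of the three vertices and of $\gamma^\pm$ lie on one circle. Every leaf is crossed by some simple axis, so adjacent triangles have the same circle. An axis crossing a lifted pants curve $ab$ also crosses, on each side, a triangle with vertex $a$ or $b$. So the circles on the two sides agree too.

Thus $\xi(\partial\Gamma)$ is a principal circle. The group $\rho(\Gamma)$ preserves this circle with its orientation, and normalizes the copy of $\mathfrak{sl}_2$ spanned by its elements $H_{xy}$. Hence $\rho$ is Fuchsian. ∎

The rest of the paper proves Theorem B.

## 4. Complete flags in $\mathbb R^N$

Here the inequality has an elementary proof, which also gives a refinement needed in §8. Put $C_N=\binom{N+1}3$. Up to factors depending on a single flag,
$$\lambda_{xy}^{C_N}=\prod_{k=1}^{N-1}|\det(x^k,y^{N-k})|.$$

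**Lemma 2.** *A positive quadruple of complete flags in $\mathbb R^N$ has $F_p\ge0$. If $N\ge4$ and $F'_p$ is the value for the induced flags on $a^{N-1}/a^1$, then $C_NF_p\ge C_{N-2}F'_p$.*

*Proof.* We use standard properties of positive flags [FG]. There are $C_N$ tuples $\nu=(i,j,k,l)$ of nonnegative integers with sum $N-2$. For each of them, $\mathbb R^N/(a^i+b^j+c^k+d^l)$ is a plane in which the four flags induce distinct, cyclically ordered lines.

Choose adapted bases. For a tuple with sum $N$, write $[i,j,k,l]=|\det(a^i,b^j,c^k,d^l)|$. Let $\nu+ab$ denote $\nu$ with its $a$- and $b$-entries raised by one, and similarly for other pairs. Ptolemy's identity in the plane gives $x_\nu+y_\nu=1$, where
$$x_\nu=\frac{[\nu+ab][\nu+cd]}{[\nu+ac][\nu+bd]},\qquad y_\nu=\frac{[\nu+ad][\nu+bc]}{[\nu+ac][\nu+bd]}.$$
The exponent of $[i,j,k,l]$ in $\prod x_\nu$ is $1_{ij>0}+1_{kl>0}-1_{ik>0}-1_{jl>0}$. It vanishes when three or four entries are positive. Hence $\prod x_\nu=X_1^{C_N}$, and likewise $\prod y_\nu=X_2^{C_N}$. So
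$$C_NF_p=\sum_\nu\big(p\log(p/x_\nu)+q\log(q/y_\nu)\big),$$
and every term is nonnegative.

Passing to $\mathbb R^N/a^1$ preserves positivity and keeps exactly the terms with $i\ge1$. Duality preserves positivity and $F_p$. So passing next to the hyperplane of the flag $a$ cannot increase the sum either. ∎

## 5. Coordinates, and the Hermitian case

For $l\in L^\circ$ define $|le_i|=e^{\alpha_i(A(l))}$ and $|lf_i|=e^{-\alpha_i(A(l))}$. These functions on the cones are the $m_i$-th roots of the Jordan determinants. In particular $|\sum\tau_ke_{ik}|=(\prod\tau_k)^{1/m_i}$.

**Lemma 3.** *For $t\in c_i$ and $s\in c_i^-$ we have $x_i(t)y_i(s)=y_i(s')\,l\,x_i(t')$, with $t'\in c_i$, $s'\in c_i^-$, $l\in L^\circ$ and*
$$A(l)=(\log D)h_i,\qquad|t'|=|t|/D,\qquad|s'|=|s|/D,\qquad D\ge1+|t||s|.$$
*If equality holds and one of $t,s$ lies in $\mathfrak g_\Theta$, then so does the other.*

*Proof.* By (F2) we may take $t=\sum\tau_ke_{ik}$ and $s=f_i$. Computing in each copy of $\mathrm{SL}_2$ gives
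$$t'=\sum\frac{\tau_k\,e_{ik}}{1+\tau_k},\qquad s'=\sum\frac{f_{ik}}{1+\tau_k},\qquad l=\exp\sum\log(1+\tau_k)\,h_{ik}.$$
So $D=\prod(1+\tau_k)^{1/m_i}\ge1+\prod\tau_k^{1/m_i}$. This is the inequality in Huber's appendix to [BP], and equality forces all $\tau_k$ to be equal. Finally, an element of $L^\circ$ fixes $h_i$, so it preserves $\mathbb Re_i$ if and only if it preserves $\mathbb Rf_i$. ∎

Fix a reduced word as in (F3), and write the elements of (1) as
$$u=x_{i_m}(t_m)\cdots x_{i_1}(t_1),\qquad v=y_{i_1}(s_1)\cdots y_{i_m}(s_m).$$
Using the lifts $U,vU,wU,u^{-1}wU$, the inequality of Theorem B becomes
$$\Delta(uv)\ge1+X,\qquad\text{where }X=\Delta(uw)\Delta(wv).\tag{7}$$
Let $\varsigma_i$ be the simple reflections and $d_i=\langle h,h_i\rangle/2=\langle h_i,h_i\rangle/4$. Let $\kappa_\mu$ be the height of the root $\varsigma_{i_1}\cdots\varsigma_{i_{\mu-1}}\alpha_{i_\mu}$.

**Lemma 4.** $X=\prod_\mu(|t_\mu||s_\mu|)^{d_{i_\mu}\kappa_\mu}$.

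*Proof.* We have $x_i(e_i)\in U^-n_iU^-$, where $n_i\in K$ lifts $\varsigma_i$ and normalizes $L$. For $t=le_i$ it follows that $x_i(t)\in U^-l'n_iU^-$, where $l'=ln_il^{-1}n_i^{-1}$ and $A(l')=(\log|t|)h_i$. These double cosets multiply along a reduced word, and $n_{i_m}\cdots n_{i_1}w\in K\cap L$. Hence
$$A(uw)=\sum_\mu(\log|t_\mu|)\,\varsigma_{i_m}\cdots\varsigma_{i_{\mu+1}}h_{i_\mu}.$$
The root $\varsigma_{i_m}\cdots\varsigma_{i_{\mu+1}}\alpha_{i_\mu}$ has height $\kappa_\mu$, because the opposition involution preserves heights. This gives $\Delta(uw)=\prod|t_\mu|^{d_{i_\mu}\kappa_\mu}$. For $\Delta(wv)$, apply $g\mapsto\theta(g)^{-1}$. ∎

**The Hermitian case.** Here $m=1$ and $d_1=\kappa_1=1$, so (7) is Lemma 3. If equality holds, then $t_1,s_1\in\mathfrak g_\Theta=\mathfrak{sl}_2$ after conjugation by $L^\circ$. The four flags then lie on a principal circle.

## 6. The split case

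Identify each cone with $\mathbb R_{>0}$. Then $\Delta=\prod\Delta_i^{d_i}$, where $\Delta_i$ is the highest weight matrix coefficient of the $i$-th fundamental representation.

Each $\Delta_i(uv)$ is a polynomial in the $t_\mu,s_\nu$ with nonnegative coefficients. In simply laced type this holds because the Chevalley generators have nonnegative matrices in the canonical basis, and the other types follow by folding [Lu]. The polynomial has constant term 1 and contains $t_\mu s_\nu$ whenever $i_\mu=i_\nu=i$.

By Hölder's inequality, each $\log\Delta_i(uv)$ is convex in the variables $\log t_\mu,\log s_\nu$. By Lemma 4, so is
$$F_p=\log\Delta(uv)-p\log X+p\log p+q\log q.$$

Choose $u,v$ in the image of $\iota$ with $X_1=p$. At this point $F_p=0$. We claim it is a critical point.

Let $\mathfrak s$ be the principal $\mathfrak{sl}_2$. By (4), the derivative of $F_p$ in any one flag is $Z\mapsto\langle H,Z\rangle$, where $H$ is a linear combination of elements $H_{xy}\in\mathfrak s$. If $Z\in\mathfrak s$, the moving flag stays on the principal circle, where $F_p\ge0$. So $H\perp\mathfrak s$. The Killing form is nondegenerate on $\mathfrak s$, hence $H=0$. By convexity, $F_p\ge0$ everywhere.

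Suppose $F_p$ vanishes at a second point. Then each $\log\Delta_i(uv)$ is affine on the segment joining the two points. So all monomials of $\Delta_i(uv)$ grow at the same exponential rate along it. Because of the constant term, this rate is zero. Thus $t_\mu s_\nu$ is constant along the segment whenever $i_\mu=i_\nu$. The two points therefore differ by conjugation by $\exp\mathfrak b$, and the second quadruple lies on a principal circle. ∎

## 7. The exceptional family

We iterate Lemma 3. Put
$$A_{\mu\nu}=A\big(x_{i_\mu}(t_\mu)\cdots x_{i_1}(t_1)\,y_{i_1}(s_1)\cdots y_{i_\nu}(s_\nu)\big).$$
Call $(\mu,\nu)$ a *cell of colour $i$* if $i_\mu=i_\nu=i$. The next lemma is an inequality version of the minor identity of Fomin and Zelevinsky [FZ].

**Lemma 5.** *The difference $A_{\mu\nu}-A_{\mu-1,\nu}-A_{\mu,\nu-1}+A_{\mu-1,\nu-1}$ vanishes unless $(\mu,\nu)$ is a cell. For a cell of colour $i$ it equals $z_{\mu\nu}h_i$, where*
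$$e^{z_{\mu\nu}}\ge1+|t_\mu||s_\nu|\exp\big(-\tfrac12\alpha_i(A_{\mu-1,\nu}+A_{\mu,\nu-1})\big).\tag{8}$$

*Proof.* Let $i=i_\mu$ and $i'=i_\nu$. By repeated use of Lemma 3, the product at $(\mu-1,\nu-1)$ has the form
$$n^-\,y_i(\sigma)\,l\,x_{i'}(\tau)\,n.$$
Here $\sigma\in c_i^-\cup\{0\}$, $\tau\in c_{i'}\cup\{0\}$ and $l\in L^\circ$, while $n^-\in U^-$ has no component of weight $-\alpha_i$ and $n\in U$ has none of weight $\alpha_{i'}$. The subgroups defined by these two conditions are normalized by $x_i$ and $y_{i'}$ respectively. So we may discard $n^-$ and $n$.

Write $x_i(t_\mu)y_i(\sigma)=y_i(\sigma')l_1x_i(t')$ and $x_{i'}(\tau)y_{i'}(s_\nu)=y_{i'}(s')l_2x_{i'}(\tau')$. Then $A_{\mu,\nu-1}=A(l_1l)$ and $A_{\mu-1,\nu}=A(ll_2)$. The difference in the statement is $A(x_i(l^{-1}t')y_{i'}(s'))$.

If $i\ne i'$, the two factors commute and the difference is zero. If $i=i'$, apply Lemma 3, noting that
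$$|l^{-1}t'|\,|s'|=|t_\mu||s_\nu|\exp\big(-\alpha_i(A(l)+\tfrac12A(l_1)+\tfrac12A(l_2))\big).\qquad∎$$

We have $\log\Delta(uv)=(z,1)$, for the inner product $(z,z')=\sum d_{i_\mu}z_{\mu\nu}z'_{\mu\nu}$ on functions of cells. Put $\psi(x)=\log(1+e^x)$ and $\phi_{\mu\nu}=\log(|t_\mu||s_\nu|)$. Then (8) reads
$$z\ge\psi(\phi-Bz),\qquad(Bz)_{\mu\nu}=\sum_{\mu'\le\mu,\ \nu'\le\nu}\tfrac12(1_{\mu'<\mu}+1_{\nu'<\nu})\,\alpha_{i_\mu}(h_{i_{\mu'}})\,z_{\mu'\nu'}.\tag{9}$$
The matrix $d_i\alpha_i(h_{i'})$ is symmetric, so the adjoint $B^*$ satisfies
$$((B-B^*)z)_{\mu\nu}=\tfrac12\sum_{\mu',\nu'}\big(\operatorname{sgn}(\mu-\mu')+\operatorname{sgn}(\nu-\nu')\big)\,\alpha_{i_\mu}(h_{i_{\mu'}})\,z_{\mu'\nu'}.\tag{10}$$

Now let $\mathfrak g_\Theta$ be of type $G_2$, with $\alpha_1$ short. Thus $\alpha_1(h_2)=-1$ and $\alpha_2(h_1)=-3$. For the word $121212$,
$$\kappa=(1,4,3,5,2,1),\qquad(r_1,r_2)=(6,10),\qquad(d_1,d_2)=(\tfrac3{28},\tfrac1{28}).$$
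Substitution gives
$$\sum_\mu d_{i_\mu}\kappa_\mu=1,\qquad\sum_\mu d_{i_\mu}\kappa_\mu\log\frac{\kappa_\mu^2}{r_{i_\mu}}=\tfrac3{28}\log\tfrac14+\tfrac1{28}\log64=0,\tag{11}$$
$$\sum_{\mu'}\operatorname{sgn}(\mu-\mu')\,\alpha_{i_\mu}(h_{i_{\mu'}})\,\kappa_{\mu'}=0\qquad(\mu=1,\dots,6).\tag{12}$$

**A comparison solution.** For $X>0$ put $\phi^0_{\mu\nu}=\log(X\kappa_\mu\kappa_\nu/r_{i_\mu})$. We solve $z^0=\psi(\phi^0-Bz^0)$ explicitly.

The cells of each colour form a $3\times3$ array. Let $\log T_i(k,l)$ be the sum of $z^0$ over the first $k$ rows and $l$ columns of colour $i$. The equations become
$$T_i(k,l)T_i(k-1,l-1)-T_i(k-1,l)T_i(k,l-1)=e^{\phi^0}\cdot\begin{cases}T_2(k-1,l-1),&i=1,\\T_1(k,l)^3,&i=2,\end{cases}$$
with $T_i(0,l)=T_i(k,0)=1$. Put $\zeta=1/(1+X)$, $\eta=1-\zeta$, and
$$P_1=\frac{1+5\zeta}6,\qquad Q_1=\frac{2+\zeta}3,\qquad R_1=\frac{1+8\zeta+6\zeta^2}{15},$$
$$P_2=\frac{1+14\zeta+60\zeta^2+50\zeta^3+10\zeta^4}{135},\qquad Q_2=\frac{3+2\zeta}5,\qquad R_2=\frac{1+9\zeta}{10}.$$
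The solution is
$$T_1=\begin{pmatrix}P_1\zeta^{-1}&Q_1\zeta^{-1}&\zeta^{-1}\\Q_1\zeta^{-1}&R_1\zeta^{-4}&\zeta^{-4}\\\zeta^{-1}&\zeta^{-4}&\zeta^{-6}\end{pmatrix},\qquad T_2=\begin{pmatrix}P_2\zeta^{-4}&Q_2\zeta^{-4}&\zeta^{-4}\\Q_2\zeta^{-4}&R_2\zeta^{-9}&\zeta^{-9}\\\zeta^{-4}&\zeta^{-9}&\zeta^{-10}\end{pmatrix}.$$
By symmetry there are twelve equations. They reduce to the polynomial identities in the following table, which also lists $e^{-z^0}$.

| $(k,l)$ | identity, colour 1 | $e^{-z^0}$ | identity, colour 2 | $e^{-z^0}$ |
|---|---|---|---|---|
| (1,1) | $P_1-\zeta=\eta/6$ | $\zeta/P_1$ | $P_2-\zeta^4=\frac85\eta P_1^3$ | $\zeta^4/P_2$ |
| (1,2) | $Q_1-P_1=\eta/2$ | $P_1/Q_1$ | $Q_2-P_2=2\eta Q_1^3$ | $P_2/Q_2$ |
| (1,3) | $1-Q_1=\eta/3$ | $Q_1$ | $1-Q_2=\frac25\eta$ | $Q_2$ |
| (2,2) | $P_1R_1-\zeta^3Q_1^2=\frac32\eta P_2$ | $\frac{\zeta^3Q_1^2}{P_1R_1}$ | $P_2R_2-\zeta^5Q_2^2=\frac52\eta R_1^3$ | $\frac{\zeta^5Q_2^2}{P_2R_2}$ |
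| (2,3) | $Q_1-R_1=\eta Q_2$ | $R_1/Q_1$ | $Q_2-R_2=\eta/2$ | $R_2/Q_2$ |
| (3,3) | $R_1-\zeta^2=\frac23\eta R_2$ | $\zeta^2/R_1$ | $R_2-\zeta=\eta/10$ | $\zeta/R_2$ |

Let $\dot z=X\,dz^0/dX$. We need two properties.

*(a) $\dot z>0$ in every cell.* It suffices to show that each $e^{-z^0}$ has positive $\zeta$-derivative. For each of the six polynomials, $\zeta\frac d{d\zeta}\log$ lies strictly between 0 and the degree. This handles the diagonal cells and $(1,3)$. For $P_i/Q_i$ and $R_i/Q_i$, the numerator of the derivative has nonnegative coefficients and positive constant term.

*(b) $B\dot z=B^*\dot z$.* The table shows that row $\mu$ and column $\mu$ of $z^0$ each sum to $\kappa_\mu\log(1+X)$. So those of $\dot z$ sum to $\kappa_\mu\eta$. Now apply (10) and (12).

**Proof of (7).** Take $X$ as in (7), and put $\pi=\psi'(\phi^0-Bz^0)>0$. Differentiating the equation for $z^0$ gives $\dot z/\pi+B\dot z=1$. By (9) and the convexity of $\psi$,
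$$(z-z^0)/\pi+B(z-z^0)\ge\phi-\phi^0.$$
Take the inner product with $\dot z$. By (a) and (b),
$$(z-z^0,1)\ge(\phi-\phi^0,\dot z)=\eta\sum_\mu d_{i_\mu}\kappa_\mu\log\frac{|t_\mu||s_\mu|\,r_{i_\mu}}{X\kappa_\mu^2}.$$
By Lemma 4 and (11), the right side is zero and the left side is $\log\Delta(uv)-\log(1+X)$. This proves (7).

If equality holds, then (8) is an equality in every cell. Conjugate so that $s_1=f_1$. Apply the equality clause of Lemma 3 successively at the cells $(1,1),(3,1),(5,1),(1,3),(1,5)$. At each step all parameters involved except one are already in $\mathfrak g_\Theta$, so that one is too. Parameters of colour 2 lie in $\mathfrak g_\Theta$ automatically. By §6, the flags lie on a principal circle. ∎

## 8. The orthogonal family

We treat $\mathfrak{so}(n+1,n')$ by induction on $n$. The case $n=1$ is Hermitian, so let $n\ge2$.

Flags are chains $x^1\subset\dots\subset x^n$ of isotropic subspaces. In this section $\langle\ ,\ \rangle$ denotes the defining bilinear form. For adapted bases, put $D_k(x,y)=|\det(\langle x_i,y_j\rangle)_{i,j\le k}|$. Up to factors depending on a single flag,
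$$\lambda_{xy}^{M_n}=\prod_{k=1}^nD_k(x,y),\qquad M_n=2\sum_{i=1}^ni^2=\tfrac12C_{2n+1}.$$

We use coordinates $v=(v_1,\dots,v_n,v_0,v_{-n},\dots,v_{-1})$, where $v_0$ lies in a Lorentzian space of signature $(1,n'-n)$ and
$$\langle v,v\rangle=\langle v_0,v_0\rangle+2\sum_i(-1)^{n+1-i}v_iv_{-i}.$$
The flags $\infty$ and $0$ are spanned by the coordinate vectors $\epsilon_1,\epsilon_2,\dots$ and $\epsilon_{-1},\epsilon_{-2},\dots$. The generators act as follows.

- For $i<n$ and $t>0$, $x_i(t)$ adds $tv_{i+1}$ to $v_i$ and $tv_{-i}$ to $v_{-i-1}$.
- For $t$ future timelike, $x_n(t)$ adds $v_{-n}t$ to $v_0$ and $\langle t,v_0\rangle+\frac12\langle t,t\rangle v_{-n}$ to $v_n$.

**Step 1: reduction of rank.** Let $v$ span $a^1$. Each of the four flags $x$ induces a flag $x'$ in $v^\perp/\mathbb Rv$. The induced quadruple is positive. Indeed, when $a=\infty$ the reduction deletes the factors $x_1(t)$, and by (F3) this sends $U_{>0}$ into the corresponding set of rank $n-1$. Let $F'_p\ge0$ be the value for the induced quadruple.

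For distinct $x,y\in\{b,c,d\}$, write the orthogonal projection of $v$ to $x^k\oplus y^k$ as $\beta+\gamma$, with $\beta\in x^k$ and $\gamma\in y^k$. Put $\sigma_k(x,y)=|\langle\beta,\gamma\rangle|$.

Choose adapted bases with $a_1=v$ and $x_i\perp v$ for $i\ge2$. Expanding a determinant and using Cramer's rule give
$$D_k(a,x)=|\langle v,x_1\rangle|\,D_{k-1}(a',x'),$$
$$D_k(x,y)\,\sigma_k(x,y)=|\langle v,x_1\rangle\langle v,y_1\rangle|\,D_{k-1}(x',y').$$
Factors depending on a single flag cancel in $F_p$. Hence $M_nF_p-M_{n-1}F'_p=\Psi(c)$, where
$$\Psi(c)=\sum_{k=1}^n\big(p\log\sigma_k(c,d)+q\log\sigma_k(b,c)-\log\sigma_k(b,d)\big)+(M_n-M_{n-1})(p\log p+q\log q).$$
This depends on $a$ only through $a^1$. It suffices to prove $\Psi\ge0$. We fix $a,b,d$ and let $c$ vary in its component $\mathcal D$ of the set of flags transverse to $b$ and $d$.

**Step 2: $\Psi$ attains its minimum.** Normalize $(d,a,b,c)=(\infty,\,u'\cdot0,\,0,\,u^{-1}\cdot0)$ with $u,u'\in U_{>0}$. Using a suitable reduced word, write
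$$u'=x_1x_2\cdots x_n(t)\cdots x_2x_1\cdot u'',\tag{13}$$
where the positive scalar parameters are suppressed and $u''$ involves only $x_2,\dots,x_n$. Then $u''$ fixes $\epsilon_{-1}$. So $v=u'\epsilon_{-1}$ has all scalar coordinates positive, and $v_0$ is a positive multiple of $t$.

Put $S_k(v)=\sum_{i\le k}(-1)^{k-i}v_iv_{-i}$. It is unchanged by $x_i$ for $i\ne k$. The generator $x_k(\tau)$ adds to it
$$\tau v_{k+1}v_{-k}\quad(k<n),\qquad\quad v_{-n}\langle\tau,v_0\rangle+\tfrac12\langle\tau,\tau\rangle v_{-n}^2\quad(k=n).$$
Thus $S_k(v)>0$. The generators only increase the coordinates of $v$, where $v_0$ is ordered by the future cone. So there is $\varepsilon>0$, depending only on $v$, such that
$$\sigma_k(c,d)=S_k(uv)\ge S_k(v)+\varepsilon\sum_{i_\mu=k}\|t_\mu\|,$$
where the $t_\mu$ are the parameters of $u$ and $\|\cdot\|$ is a Euclidean norm. The same holds with $b$ and $d$ interchanged.

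On a sublevel set of $\Psi$, the flag $c$ therefore stays in a compact set of flags transverse to both $b$ and $d$. So $\Psi$ attains its minimum on $\mathcal D$.

**Step 3: a minimizer lies in a split subspace.** Put $W=b^n\oplus d^n\oplus\mathbb Rv$. Since $v_0$ is timelike, $W$ has signature $(n+1,n)$. Let $c$ minimize $\Psi$. We show that $c^n\subset W$.

For $x\in\{b,d\}$, let $\beta_k^x+\gamma_k^x$ be the projection of $v$ to $x^k\oplus c^k$. The number $\langle\beta^x_k,\gamma^x_k\rangle$ is the critical value of $\langle v,\beta+\gamma\rangle-\langle\beta,\gamma\rangle$ on $x^k\times c^k$. So its derivative under $c\mapsto e^{\varepsilon Z}c$ is $\langle v-\beta_k^x,Z\gamma_k^x\rangle$. Criticality of $\Psi$ for all skew $Z$ gives
$$\sum_{x\in\{b,d\}}\ \sum_{k=1}^n\delta_k^x\ \gamma_k^x\wedge(v-\beta_k^x)=0,\tag{14}$$
with nonzero coefficients $\delta_k^x$.

By Step 2, all scalar coordinates of $v$ in a frame adapted to $(x,c)$ are nonzero. So $(\beta_k^x)_k$ is a basis of $x^n$, and $(\gamma_k^x)_k$ is a basis of $c^n$. Hence the $2n$ vectors $v-\beta_k^x\in W$ are linearly independent. Contracting (14) with any linear form that vanishes on $W$ shows that the form kills every $\gamma_k^x$. Thus $c^n\subset W$.

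**Step 4: conclusion.** After conjugation by $L^\circ$, we have $\mathfrak{so}(W)=\mathfrak g_\Theta$. The involution equal to $1$ on $W$ and $-1$ on $W^\perp$ preserves the cones and fixes $0$, $\infty$ and $c$. By uniqueness of the parameters in (F3), all parameters of $u$ lie in $\mathfrak g_\Theta$.

The parameter $t$ in (13) also lies in $\mathfrak g_\Theta$. Replace $u''$ by a product with parameters in $\mathfrak g_\Theta$. This changes neither $a^1$ nor $\Psi$, and the quadruple is now positive for $\mathfrak{so}(n+1,n)$.

Complete its flags by their orthogonal complements in $W$. The formulas for the generators show that this gives a positive quadruple of complete flags in $W\cong\mathbb R^{2n+1}$, with the same $F_p$ and $F_p'$. Lemma 2 gives
$$2\Psi(c)=C_{2n+1}F_p-C_{2n-1}F'_p\ge0.$$
So $\Psi\ge0$ on $\mathcal D$, and $F_p\ge0$ by induction.

Finally, suppose the original quadruple has $F_p=0$. Then $\Psi(c)=0$, so $c$ is a minimizer and $c^n\subset W$. The function $F_p$ is invariant under $(a,b,c,d)\mapsto(c,d,a,b)$, so also $a^n\subset b^n+d^n+c^1\subset W$. The same involution shows that all parameters of $u$ and $u'$ lie in $\mathfrak g_\Theta$. By §6, the four flags lie on a principal circle.

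This completes the proofs of Theorems B and A. ∎
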